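\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\At}{\widetilde{A}}
\DeclareMathOperator{\dist}{dist}

\title{Approximating minimal graphs by entire minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Runge theorem for the minimal surface system in every dimension $n\geq3$: each solution on a ball is a smooth limit of entire solutions, provided that the codimension is allowed to increase. The entire graphs have Euclidean volume growth, and they can be chosen stable whenever the given graph is stable. In particular, every minimal graph of codimension one over a ball is a limit of stable entire minimal graphs. The theorem is false for $n=2$. The proof makes the boundary metric round by adding small oscillating components, and then attaches a conical end built from spherical harmonics of high degree.
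\end{abstract}
\maketitle

\section{Introduction}

A basic question about an elliptic equation is how much freedom remains when a solution is required to exist on all of $\R^n$. For the Laplace equation nothing is lost, since a harmonic function on a ball is a limit of harmonic polynomials. For the minimal surface equation almost everything is lost: entire solutions are affine for $n\leq7$ \cite{Simons}, and the first nontrivial ones appear in dimension eight \cite{BDG}. In higher codimension there are more examples. Tsai, Tsui, Wan and Wang \cite{TTWW1} constructed explicit entire minimal graphs of every odd dimension $n\geq 3$ by evolving planes, and raised the question of their stability. These graphs are ruled, and other familiar examples are holomorphic, special Lagrangian or highly symmetric. In this work we show that no such structure is forced. When $n\geq3$ and the codimension is unrestricted, entire minimal graphs are dense among all minimal graphs over a ball, and the same holds within the class of stable graphs.

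We first fix the terminology.

\begin{definition}
A smooth map $f:\Omega\subset\R^n\to\R^m$ is a \emph{solution} if it satisfies the minimal surface system
\begin{equation}\label{mss}
g^{ij}\partial_i\partial_jf=0,\qquad g_{ij}=\delta_{ij}+\partial_if\cdot\partial_jf,
\end{equation}
that is, if its graph is minimal \cite{LO}. It is \emph{entire} if $\Omega=\R^n$. It is \emph{stable} if the second variation of area of its graph is nonnegative on all compactly supported normal fields.
\end{definition}

Adding zero components to a solution gives a solution $(f,0)$ with the same graph. This allows us to compare different codimensions.

\begin{definition}
Let $B\subset\R^n$ be an open ball. A solution $f:B\to\R^m$ is a \emph{limit} of solutions $F_j$ with values in $\R^m\times\R^{M_j}$ if the Euclidean norms of $F_j-(f,0)$ and of each of its derivatives tend to zero uniformly on compact subsets of $B$.
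\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq3$ and $m\geq1$, and let $f$ be an $\R^m$-valued solution of \eqref{mss} on a neighborhood of a closed ball $\overline B\subset\R^n$. For every $\varepsilon>0$ and $\ell\geq0$ there are an integer $M$ and an entire solution $F:\R^n\to\R^{m+M}$ such that
\[
\|F-(f,0)\|_{C^\ell(\overline B)}<\varepsilon .
\]
The graph of $F$ has Euclidean volume growth. If $f$ is stable, then $F$ can be chosen stable.
\end{theorem}

\begin{example}
A solution with $m=1$ is always stable. Hence every minimal graph of codimension one over a ball in $\R^n$, $n\geq3$, is a limit of stable entire minimal graphs. For $n\leq7$ this applies although the only entire solutions of codimension one are affine.
\end{example}

The hypothesis $n\geq3$ cannot be removed; see Appendix \ref{app}. The integer $M$ in our construction tends to infinity as $\varepsilon\to0$, and we do not know whether it can be bounded in terms of $n$ and $m$.

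The proof has two steps, and both use the following notion.

\begin{notation}
For a submanifold with second fundamental form $A$, put
\[
\At V=\sum_{i,j}\langle A_{ij},V\rangle A_{ij},\qquad L_\theta=\Delta^\perp+\theta\At\quad(0\leq\theta\leq1).
\]
Thus $L_1$ is the Jacobi operator. Throughout, $\Theta$ is either $\{1\}$ or $[0,1]$. A solution that is smooth on $\overline B$ is \emph{$\Theta$-nondegenerate} if, for each $\theta\in\Theta$, the operator $L_\theta$ on its graph has trivial kernel under the Dirichlet condition. Its \emph{boundary metric} is the metric that the graph induces on $\partial B$.
\end{notation}

\begin{theorem}\label{metric}
Let $f$ be a $\Theta$-nondegenerate solution on $\overline B$ with boundary metric $\gamma$. Let $\gamma'$ be a smooth metric on $\partial B$ such that $\gamma'-\gamma$ is positive definite. Then $f$ is a limit of $\Theta$-nondegenerate solutions on $\overline B$ whose boundary metric is exactly $\gamma'$.
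\end{theorem}

\begin{theorem}\label{end}
Let $n\geq3$, and let $f$ be a $\Theta$-nondegenerate solution on $\overline B$ whose boundary metric is a constant multiple of the standard metric of $\partial B$. Then $f$ is a limit of entire solutions whose graphs have Euclidean volume growth. If $\Theta=[0,1]$, these solutions are stable.
\end{theorem}

For conformal minimal surfaces there is an extensive Runge theory based on the Weierstrass representation; see \cite{AL,AFL}. It concerns parametrized surfaces rather than entire graphs. Enciso, Garc\'ia-Ferrero and Peralta-Salas \cite{EGP} construct nearly flat minimal graphs over a ball with prescribed level sets. Earlier entire graphs of higher codimension include those of Osserman \cite{Os}, the special Lagrangian graph of Warren \cite{Warren}, and the equivariant resolutions of Lawson--Osserman cones in \cite{DY,XYZ}. We are not aware of an earlier density theorem for entire minimal graphs in dimension $n\geq3$.

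Concerning stability, Micallef \cite{Mi} proved that a stable entire two-dimensional minimal graph in $\R^4$ is holomorphic, and Sagman and Thalmaier \cite{ST} proved holomorphicity for stable minimal immersions of $\C$ in any codimension. Tsai, Tsui, Wan and Wang \cite{TTWW2} recently showed that the three-dimensional helicoid in $\R^5$ is unstable, while its analogues of odd dimension $n\geq5$ are area-minimizing entire graphs. Theorem \ref{main} shows that for $n\geq3$ a stable entire graph can be locally as close as we wish to any stable graph.

Several ingredients of the proof are classical. The oscillating boundary data in Section \ref{sec:metric} are Nash's twists \cite{N54}. The ends are built from the standard minimal immersions of spheres \cite{dCW}, with an equivariant profile in the spirit of \cite{LO,DY,XYZ}. Perturbing conical minimal submanifolds in weighted spaces goes back to \cite{CHS}. The main point here is a linear estimate that is uniform as the frequency and the codimension tend to infinity. It rests on the stability of an explicit minimal submanifold of Hilbert space.

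\subsection{Scope of the Paper}
\begin{itemize}
\item Section \ref{sec:metric} proves Theorem \ref{metric}.
\item Section \ref{sec:layer} introduces the model layer and proves a Liouville theorem for its Jacobi fields.
\item Section \ref{sec:ansatz} attaches an approximately minimal end to a given graph.
\item Section \ref{sec:end} corrects this end and proves Theorem \ref{end}.
\item Section \ref{sec:main} deduces Theorem \ref{main}.
\item Appendix \ref{app} treats the case $n=2$.
\end{itemize}

\section{The Boundary Metric and Proof of Theorem \ref{metric}}\label{sec:metric}

We increase the boundary metric in steps whose relative size depends only on $n$.

\begin{lemma}\label{step}
There is $\delta=\delta(n)>0$ such that Theorem \ref{metric} holds whenever $\sigma=\gamma'-\gamma$ satisfies $0<\sigma\leq\delta\gamma$.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $n$, while $C_f$ may also depend on $f$ and $\sigma$. Neither depends on the large parameter $K$. Pointwise norms and distances are taken in the induced metric $g_0$ of $f$, and $D^2$ is the coordinate Hessian.

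By Nash's theorem \cite{N56} there is a smooth map $\Psi:\partial B\to\R^{N_0}$, with $N_0=N_0(n)$, that induces $\sigma$. The map
\[
\Psi_K=\frac{\sqrt\delta}{K}\Bigl(e^{iK\Psi^j/\sqrt\delta}\Bigr)_{j=1}^{N_0}:\partial B\to\C^{N_0}
\]
also induces $\sigma$. For large $K$ it satisfies $|\nabla^j\Psi_K|\leq C\sqrt\delta K^{j-1}$ for $j=0,1,2$. We seek a solution $(f+v,w)$ with $v=0$ and $w=\Psi_K$ on $\partial B$. Its boundary metric will be $\gamma+\sigma$.

\emph{Step 1: the new components.}
Choose $r_0>0$ so that the coefficients of $g_0$ have relative oscillation at most $\delta$ on balls of radius $r_0$. Put
\[
r=\min\{\dist(\cdot,\partial B),r_0\}+K^{-1}.
\]
Let $\mathcal S$ be the closed convex set of pairs $(v,w)\in C^1(\overline B)$ with
\[
\|v\|_{C^1}\leq K^{-1/(4n)},\qquad |w|\leq\frac{\sqrt{N_0\delta}}{K},\qquad|Dw|\leq\frac{C_1\sqrt\delta}{Kr},
\]
where $C_1$ is chosen below. For $(v,w)\in\mathcal S$, let $g$ be the induced metric of $(f+v,w)$. Then $|g-g_0|\leq C_1^2\delta+o(1)$ as $K\to\infty$. Moreover, $g\to g_0$ locally uniformly in $B$, uniformly over $\mathcal S$.

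Let $\tilde w\in W^{2,2n}$ solve $g^{ij}\partial_i\partial_j\tilde w=0$ with $\tilde w=\Psi_K$ on $\partial B$. The maximum principle gives $|\tilde w|\leq\sqrt{N_0\delta}/K$. Near a point $x$, normalize $g_0(x)$ to be the identity and dilate by $r(x)^{-1}$. The coefficients are then within $C(1+C_1^2)\delta+o(1)$ of the identity. Boundary estimates are needed only where $r\leq2/K$, and at that scale $\partial B$ is almost flat. The local $W^{2,2n}$ estimates \cite[Theorems 9.11 and 9.13]{GT} therefore give
\begin{equation}\label{west}
|D\tilde w(x)|+r\Bigl(r^{-n}\int_{B_{r/8}(x)\cap B}|D^2\tilde w|^{2n}\Bigr)^{1/(2n)}\leq\frac{C\sqrt\delta}{Kr},\qquad r=r(x),
\end{equation}
provided that $(1+C_1^2)\delta$ is below a dimensional constant. We take $C_1$ to be the constant in \eqref{west}, and then take $\delta$ small.

\emph{Step 2: the old components.}
The inverse metric is an even function of $Dw$. Hence
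\[
g^{ij}=g_0^{ij}+G^{ij}(Dv)+R^{ij},\qquad |R|\leq C_f(|Dv|^2+|Dw|^2),
\]
where $G^{ij}$ is linear and depends only on $f$. Consider the problem
\[
\mathcal L\tilde v:=g^{ij}\partial_i\partial_j\tilde v+G^{ij}(D\tilde v)\,\partial_i\partial_jf=-R^{ij}\partial_i\partial_jf,\qquad\tilde v|_{\partial B}=0 .
\]
The principal part is scalar, and it is a small perturbation of a fixed continuous one. So for small $\delta(n)$,
\[
\|\tilde v\|_{W^{2,2n}}\leq C_f\bigl(\|\mathcal L\tilde v\|_{L^{2n}}+\|\tilde v\|_{W^{1,2n}}\bigr).
\]
For large $K$ the last term can be dropped. Otherwise a weak limit would give a nonzero solution $\tilde v$ of the linearization of \eqref{mss} at $f$, with zero boundary values. The normal part of $(0,\tilde v)$ would then be a nonzero Dirichlet Jacobi field, contrary to $1\in\Theta$.

Thus $\mathcal L$, which has index zero, is uniformly invertible. Since $\|(Kr)^{-2}\|_{L^{2n}}\leq C_fK^{-1/(2n)}$, we obtain
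\begin{equation}\label{vest}
\|\tilde v\|_{W^{2,2n}}\leq C_fK^{-1/(2n)} .
\end{equation}
For large $K$, the map $(v,w)\mapsto(\tilde v,\tilde w)$ is a continuous compact map of $\mathcal S$ into itself. By Schauder's theorem it has a fixed point, and then $F_K=(f+v,w)$ solves \eqref{mss}. It is smooth on $\overline B$ by elliptic regularity. By \eqref{west}, \eqref{vest} and interior estimates, $f$ is the limit of the $F_K$.

\emph{Step 3: nondegeneracy.}
The graph of $F_K$ satisfies $|A|\leq C(|D^2f|+|D^2v|+|D^2w|)$. Let $u\in H^1_0(B)$. By \eqref{vest} and the Sobolev inequality, $\int|D^2v|^2u^2\leq o(1)\|u\|_{H^1}^2$. By \eqref{west}, the Sobolev inequality on the balls $B_{r/8}(x)$, and Hardy's inequality,
\[
\int|D^2w|^2u^2\leq C\delta\int\bigl(|\nabla u|^2+r^{-2}u^2\bigr)\leq C\delta\int|\nabla u|^2+C_f\int u^2 .
\]
Decrease $\delta(n)$ if necessary and take $u=|V|$. For normal fields $V$ vanishing on the boundary, this gives
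\[
\int|A|^2|V|^2\leq\frac12\int|\nabla^\perp V|^2+C_f\int|V|^2 .
\]
Suppose that along a sequence $K\to\infty$ there are Dirichlet solutions of $L_{\theta_K}V_K=0$ with $\theta_K\in\Theta$ and $\|V_K\|_{L^2}=1$. Then the $V_K$ are bounded in $H^1_0(B;\R^{n+m+2N_0})$. A subsequence converges in $L^2$ to a nonzero Dirichlet solution of $L_\theta V=0$ on the graph of $(f,0)$, with $\theta\in\Theta$. The added components of $V$ are harmonic, so they vanish. This contradicts the nondegeneracy of $f$.
\end{proof}

To prove Theorem \ref{metric}, choose $J$ so large that $\sigma=(\gamma'-\gamma)/J$ satisfies $\sigma\leq\delta\gamma$. Then $\sigma\leq\delta(\gamma+j\sigma)$ for every $j\geq0$. Apply Lemma \ref{step} $J$ times and take a diagonal sequence.

\section{The Model Layer}\label{sec:layer}

From now on $d=n-1\geq2$, and the constants $c,C>0$ are independent of the frequency $K$.

\subsection{The layer and its tangent cone}
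Give $S^{d-1}$ its invariant probability measure. Let $\E$ be the real Hilbert space of functions $v\in L^2(S^{d-1};\C)$ with $v(-\xi)=\overline{v(\xi)}$. Its complexification is $L^2(S^{d-1};\C)$. Define
\[
Y:\R^d\to\E,\qquad Y(y)(\xi)=e^{i\sqrt d\,\xi\cdot y}.
\]
The vectors $Y$ and $Y_i=\partial_iY$ are orthonormal, and $\Delta Y=-dY$. Define $h,a,z$ on $\R$ by
\[
a=\sqrt{1+h^2},\qquad h'=\sqrt{1-a^{-2d}},\qquad h(0)=1,\qquad z(t)=-\int_t^\infty a^{-d}.
\]
Then $h>0$, $h'^2+z'^2=1$ and $h''=d\,ha^{-2d-2}$. As $t\to-\infty$, we have $h=O(e^{\sqrt d\,t})$ and $z=t+O(1)$. As $t\to+\infty$, we have $h=t+O(1)$ and $|z|\asymp t^{1-d}$. The convergence of the integral defining $z$ is where $n\geq3$ enters.

\begin{definition}
The \emph{layer} is the immersion $(t,y)\mapsto(y,z(t),h(t)Y(y))$ of $\R\times\R^d$ in $\R^{d+1}\oplus\E$. The \emph{cone} is the immersion $(t,y)\mapsto(0,0,tY(y))$, $t>0$.
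\end{definition}

The layer has metric $dt^2+a^2dy^2$. With $\Delta_t=a^{-d}\partial_ta^d\partial_t$, we have
\begin{equation}\label{harm}
\Delta_tz=0,\qquad\Delta_th=d\,a^{-2}h,
\end{equation}
so the layer is minimal. It is asymptotic to a half-space as $t\to-\infty$, and its rescalings at $t\to+\infty$ converge to the cone. Put
\[
\rho=|z|/z',\qquad\psi=|z|^\beta,\qquad\beta=\frac1{2d-2}.
\]
Then $\rho\asymp1+|t|$. Also $\psi\asymp|t|^\beta$ at $-\infty$ and $\psi\asymp t^{-1/2}$ at $+\infty$, and
\begin{equation}\label{barrier}
\Delta_t\psi=-\beta(1-\beta)\rho^{-2}\psi .
\end{equation}
After dilation by $\rho^{-1}$, each point has a chart of fixed size in which the metric is uniformly positive and the derivatives of the immersion are uniformly bounded. We refer to estimates in such charts as estimates \emph{at scale $\rho$}.

We shall use two general facts. First, Schauder estimates for $L_\theta$ do not depend on the dimension of the ambient space. Indeed, $L_\theta V$ is the componentwise Laplacian of $V$ plus lower order terms, whose operator norms are controlled by $A$ and its derivatives. One applies the scalar estimates to $\langle V,e\rangle$, takes the supremum over unit vectors $e$, and interpolates.

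Second, suppose that immersions in a Hilbert space converge in norm in $C^\infty_{\rm loc}$, and that $V_j$ are locally bounded normal fields with $L_{\theta_j}V_j\to0$ in $C^{1/2}_{\rm loc}$. Then a subsequence converges weakly to a solution $V$ of $L_\theta V=0$. Since $\At$ has finite rank, $\At V_j\to\At V$ in norm. In particular, $V\neq0$ if $\At V_j$ stays away from zero at a convergent sequence of points.

\subsection{The second variation}
Put
\[
n_0=(0,-h',z'Y),\qquad n_i=a^{-1}(-h\mathbf e_i,0,Y_i)\quad(1\leq i\leq d).
\]
A normal field on the layer decomposes orthogonally as $V=\sum_{l\geq0}V_l$. Here $V_0$ is a multiple of $n_0$, $V_1$ lies in the span of $n_1,\dots,n_d$, and for $l\geq2$ the field $V_l$ is $Y$ times a spherical harmonic of degree $l$ in $\xi$. These frames are normally parallel in $t$, and in them the coefficients of $L_\theta$ do not depend on $y$. We always take convolutions and Fourier transforms in $y$ with respect to these frames.

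Write $u_l=|V_l|$. The $\E$-component of $V$ is $Yv=Y\sum v_l$, where $v_l$ has degree $l$ and
\[
\|v_l\|=\tau_lu_l,\qquad\tau_0=z'=a^{-d},\quad\tau_1=a^{-1},\quad\tau_l=1\ \ (l\geq2).
\]
In the orthonormal frame $e_0=\partial_t$, $e_i=a^{-1}\partial_{y_i}$,
\[
A_{00}=d\,ha^{-d-2}n_0,\qquad A_{0i}=h'a^{-2}n_i,\qquad A_{ij}=-ha^{-d-2}\delta_{ij}n_0+ha^{-2}(Y_{ij}+\delta_{ij}Y).
\]
The fourth moments of $\xi$ give $\sum_{i,j}|\langle Y_{ij}+\delta_{ij}Y,V\rangle|^2=\frac{2d}{d+2}u_2^2$. The tangential part of $\partial_{e_i}V$ has components $-\langle A(e_i,\cdot),V\rangle$. Therefore
\begin{equation}\label{q}
q(V):=\sum_{i=1}^d|\nabla^\perp_{e_i}V|^2-\langle\At V,V\rangle=a^{-2}|\partial_yV|^2-\sum_lW_lu_l^2,
\end{equation}
where $W_l=0$ for $l\geq3$ and
\[
W_0=d(d+2)h^2a^{-2d-4},\qquad W_1=3h'^2a^{-4},\qquad W_2=\frac{4d}{d+2}h^2a^{-4}.
\]

Now let $V=e^{i\eta\cdot y}V(t)$ be a complexified field with a single frequency $\eta$, and write $|\eta|=\sqrt d\,p$. On such fields $L_\theta=\Delta_t-\mathcal Q_\theta(t)$, where $\mathcal Q_\theta$ is bounded and self-adjoint, and $\langle\mathcal Q_\theta V,V\rangle\geq q(V)$. Set
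\[
\mu=\min\{1,p^2\},\qquad\mu'=\max\{1,p^2\},\qquad\pi_0=1,\qquad\pi_l=\frac{l+d-2}{2l+d-2}\geq\frac12\quad(l\geq1),
\]
\[
D_l=\sqrt{\mu\pi_l}\,\tau_{l+1}u_l-\sqrt{\mu'(1-\pi_{l+1})}\,\tau_lu_{l+1}.
\]

\begin{lemma}\label{squares}
On the layer,
\[
q(V)\geq\Bigl(\mu\frac{\Delta_t\tau_0}{\tau_0}+(1-\mu)\frac{\Delta_th'}{h'}\Bigr)u_0^2+\sum_{l\geq1}\frac{\Delta_t\tau_l}{\tau_l}u_l^2+\frac{2d}{a^2}\sum_{l\geq0}D_l^2 .
\]
On the cone, $q(V)\geq0$ for every frequency.
\end{lemma}

\begin{proof}
After a rotation, $\eta$ points in the first coordinate direction. Then
\[
|\partial_yV|^2=d\sum_l(\tau_l^2+p^2)u_l^2+2dp\,\langle\xi_1v,v\rangle .
\]
Multiplication by $\xi_1$ changes the degree by $\pm1$. Consider the harmonics whose degree in the variables $\xi_2,\dots,\xi_d$ is $j$. By the Gegenbauer recurrence \cite[\S4.7]{Sz}, the squared coefficient linking degrees $l$ and $l+1$ is
\[
\frac{(l+1-j)(l+j+d-2)}{(2l+d)(2l+d-2)}\leq\pi_l(1-\pi_{l+1})\qquad(l\geq1).
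\]
For $l=0$ it is $1/d=\pi_0(1-\pi_1)$. Since $\mu\mu'=p^2$, it follows that
\begin{align}
\frac{|\partial_yV|^2}{d}&\geq\sum_l(\tau_l^2+p^2)u_l^2-4p\sum_l\sqrt{\pi_l(1-\pi_{l+1})}\,\tau_l\tau_{l+1}u_lu_{l+1}\label{cross}\\
&=\sum_lb_l(p)u_l^2+2\sum_lD_l^2,\notag
\end{align}
where
\[
b_l(p)=\tau_l^2+p^2-2\mu\pi_l\tau_{l+1}^2-2\mu'(1-\pi_l)\tau_{l-1}^2,
\]
and the last term is absent for $l=0$.

If $p\geq1$, then $b_l(p)\geq b_l(1)$ for all $l$, because $2(1-\pi_l)\tau_{l-1}^2\leq1$. If $p\leq1$, then
\[
b_l(p)-b_l(1)=(1-p^2)(2\pi_l-1)\geq0\quad(l\geq1),\qquad b_0(p)=\mu b_0(1)+(1-\mu)\tau_0^2 .
\]
It remains to check that
\[
d\,a^{-2}b_l(1)-W_l=\frac{\Delta_t\tau_l}{\tau_l},\qquad d\,a^{-2}\tau_0^2-W_0=\frac{\Delta_th'}{h'} .
\]
For $l\geq2$, both sides of the first identity vanish. The other cases follow from the formulas
\begin{align*}
\Delta_t\tau_0/\tau_0&=d\,a^{-2}-2d\,a^{-4}+d\,a^{-2d-2}-W_0,\\
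\Delta_t\tau_1/\tau_1&=(2-d)a^{-2}+d\,a^{-4}-2a^{-2d-2}-W_1,\\
\Delta_th'/h'&=d\,a^{-2d-2}-W_0,
\end{align*}
which are obtained by substituting $h'^2=1-a^{-2d}$ and $h''=d\,ha^{-2d-2}$.

On the cone, $V_0+V_1$ is the $\R^{d+1}$-component of $V$. Formula \eqref{q} and the inequality in \eqref{cross} hold with $a=t$, $\tau_0=\tau_1=W_0=W_1=0$ and $W_2=4d/((d+2)t^2)$. The cross terms with $l=0,1$ vanish. Complete the squares in the other terms as above. The remaining coefficient of $u_2^2$ in \eqref{cross} is
\[
1+p^2-2\mu\pi_2\geq2(1-\pi_2)=\frac4{d+2},
\]
and the other coefficients are nonnegative. Hence $q\geq0$.
\end{proof}

\subsection{Liouville theorems}

\begin{lemma}\label{cone}
Let $0<t_0\leq\infty$ and $\theta\in[0,1]$. Suppose that $L_\theta V=0$ on the part $t<t_0$ of the cone and that $|V|\leq Ct^{-1/2}$. If $t_0<\infty$, suppose also that $V=0$ at $t=t_0$. Then $V=0$.
\end{lemma}

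\begin{proof}
Put $\zeta(y)=\exp(-\frac14\sqrt{1+|y|^2})$ and $u(t)=(\int\zeta^2|V|^2dy)^{1/2}$. By Lemma \ref{squares} and Plancherel's theorem, $\int q(\zeta V)\,dy\geq0$ on each slice. Multiply the equation by $\zeta^2V$ and integrate in $y$. Since $|\partial_y\zeta|\leq\zeta/4$, we obtain
\[
u''+\frac dtu'+\frac{u}{16t^2}\geq0\qquad\text{where }u>0 .
\]
The function $t^{-1/4}+t^{-3/4}$ satisfies the strict reverse inequality. The quotient of $u$ by this function tends to zero at both ends of $(0,t_0)$, and it cannot have a positive maximum. So $u=0$.
\end{proof}

\begin{proposition}\label{liouville}
Let $\theta\in[0,1]$. If $L_\theta V=0$ on the layer and $|V|\leq C\psi$, then $V=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to one frequency.}
Kato's inequality gives $\Delta|V|\geq-|\At V|$ where $V\neq0$. The function $\log(2+t^2+|y|^2)$ has bounded derivatives at scale $\rho$. Apply \eqref{barrier} at a maximum point of $|V|/\psi-\epsilon\log(2+t^2+|y|^2)$, and let $\epsilon\to0$. This shows that every solution with $|V|\leq C\psi$ satisfies
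\begin{equation}\label{mp}
\sup\frac{|V|}{\psi}\leq C\sup\frac{\rho^2|\At V|}{\psi}.
\end{equation}

Suppose that $V\neq0$, and let $\eta$ lie in the support of its Fourier transform in $y$. Convolving with Schwartz functions, we obtain complex solutions $V^{(j)}$ with $\sup|V^{(j)}|/\psi=1$ whose Fourier support lies within $1/j$ of $\eta$. By \eqref{mp} and a translation in $y$, we may assume that $\rho^2|\At V^{(j)}|\geq c\psi$ at points $(t_j,0)$.

The sequence $t_j$ is bounded below, since $\rho|A|\to0$ as $t\to-\infty$. It is also bounded above. Otherwise, after dilating the layer by $t_j^{-1}$, a subsequence of $V^{(j)}/\psi(t_j)$ would converge weakly to a nonzero solution on the cone, contrary to Lemma \ref{cone}. So a subsequence converges weakly to a nonzero solution on the layer. This limit is bounded in $y$ and has Fourier support $\{\eta\}$. Hence we may assume that $V=e^{i\eta\cdot y}V(t)$.

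\emph{Step 2: decay.}
As $t\to-\infty$, we have $q(V)\geq-Ce^{ct}|V|^2$, because $A$ decays exponentially. As $t\to+\infty$, the form $q$ differs from that of the cone by $O(t^{-3})|V|^2$, so $q(V)\geq-Ct^{-3}|V|^2$.

Recall that $\Delta_t=a^{-2d}\partial_z^2$. Near $-\infty$, it follows that $|V|+Ce^{cz}$ is a convex function of $z$ for suitable $c$ and $C$. It grows sublinearly, so it is bounded. Near $+\infty$, the function $|V|$ is a subsolution of $\Delta_t+Ct^{-3}$, while $t^{-1/4}$ and $t^{5/4-d}$ are supersolutions. Since $|V|=o(t^{-1/4})$, comparison gives $|V|\leq Ct^{5/4-d}$.

\emph{Step 3: vanishing.}
Let $\chi_T(t)=\chi(t/T)$, where $\chi$ has compact support and equals $1$ near $0$. The equation and Step 2 give
\[
\int\bigl(|\nabla^\perp_t(\chi_TV)|^2+q(\chi_TV)\bigr)a^d\,dt\leq\int\chi_T'^2|V|^2a^d\,dt\leq C\bigl(T^{-1}+T^{3/2-d}\bigr)\longrightarrow0 .
\]
For $\tau>0$ and compactly supported $u$,
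\[
\int\Bigl(u'^2+\frac{\Delta_t\tau}{\tau}u^2\Bigr)a^d\,dt=\int\tau^2\bigl((u/\tau)'\bigr)^2a^d\,dt .
\]
By Lemma \ref{squares}, the energy of $\chi_TV$ therefore dominates a sum of integrals of squares. Letting $T\to\infty$, we find that all these squares vanish for $V$.

Thus $u_l$ is constant for $l\geq2$, and hence zero by decay. Moreover, every $D_l$ vanishes. If $p>0$, then $D_1=D_0=0$ gives $u_1=u_0=0$. If $p=0$, then $D_0=0$ gives $u_1=0$. In that case $u_0/h'$ is constant, and decay gives $u_0=0$. So $V=0$, a contradiction.
\end{proof}

\section{The Conical-End Ansatz}\label{sec:ansatz}

Let $f$ be as in Theorem \ref{end}. Denote its graph by $\Sigma$, and the inclusion by $X_0:\Sigma\to\R^N$, where $N=n+m$. After a translation and a dilation, $\partial B=\{R\omega:\omega\in S^d\}$ and the boundary metric is the unit round metric $g_S$.

Use Fermi coordinates $(\omega,s)$, $-2s_0\leq s\leq0$, near $\partial\Sigma$. The small constant $s_0$ is fixed in the proof of Proposition \ref{linear}. Put
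\[
\varphi=X_0(\cdot,0),\qquad\nu=\partial_sX_0(\cdot,0).
\]
The first $n$ components of $\varphi$ are $R\omega$. The first $n$ components $\nu_x$ of $\nu$ satisfy $\nu_x\cdot\omega>0$, since $\nu$ is the outward conormal of a graph.

\subsection{Spherical harmonics of high degree}
Let $E_k$ be the space of spherical harmonics of degree $k$ on $S^d$, and put
\[
\lambda_k=k(k+d-1),\qquad K=\sqrt{\lambda_k/d}.
\]
Let $Y_k$ be the standard map from $S^d$ to the unit sphere of $E_k$ \cite{dCW}. With respect to the metric $K^2g_S$, it is isometric and satisfies $\Delta Y_k=-dY_k$. By elliptic estimates, its derivatives of each order in this metric are bounded independently of $k$.

\begin{lemma}\label{hilbert}
Let $y$ be normal coordinates for $K^2g_S$ about any point. There are linear isometries $\iota_k:E_k\to\E\oplus\E$ such that $\iota_kY_k\to(Y,0)$ in $C^\infty_{\rm loc}(\R^d)$ as $k\to\infty$.
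\end{lemma}

\begin{proof}
For points at angular distance $\vartheta$, the addition theorem and Laplace's formula give
\[
\langle Y_k(\omega),Y_k(\omega')\rangle=\int_{S^{d-1}}(\cos\vartheta+i\xi_1\sin\vartheta)^k\,d\xi .
\]
Since $k/K\to\sqrt d$, we get $\langle Y_k(y),Y_k(y')\rangle\to\langle Y(y),Y(y')\rangle$.

Choose points $y^1,y^2,\dots$ such that the $Y(y^i)$ are linearly independent and have the same closed span as the image of $Y$. Apply the Gram--Schmidt process to the $Y(y^i)$, and also to the first $j_k$ of the vectors $Y_k(y^i)$, where $j_k\to\infty$ slowly. Let $\iota_k$ match the resulting orthonormal vectors, and let it send their orthogonal complement into the second summand. Each coefficient of $\iota_kY_k(y)$ in the first summand converges to the corresponding coefficient of $Y(y)$. Both are unit vectors, so the convergence is in norm. The derivative bounds then give smooth convergence.
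\end{proof}

\subsection{The approximate solution}
Expand $\varphi=\sum\varphi_l$ in spherical harmonics. Since $\varphi$ is smooth, every $C^j$ norm of $\varphi_l$ decays faster than any power of $l$. Define $\alpha_l\geq0$ by
\[
\alpha_l(\alpha_l+d-1)=\lambda_l/K^2 .
\]
Then $\alpha_l\leq\lambda_l/K^2$ and $\alpha_1\asymp K^{-2}$. For large $K$ we have $\alpha_l\leq1/16$ whenever $l\leq\sqrt K$.

Introduce the variable $t$ by $s=z(t)/K$, so that $\partial\Sigma$ corresponds to $t=+\infty$. Let $\chi(s)$ equal $1$ for $s\geq-s_0$ and vanish near $s=-2s_0$ and in the rest of $\Sigma$. Let $\zeta(t)$ vanish for $t\leq0$ and equal $1$ for $t\geq1$. On the interior $\Sigma^\circ$, define
\begin{equation}\label{ansatz}
X_K=\bigl(KX_0+K\chi\Phi,\ \chi hY_k\bigr):\Sigma^\circ\to\R^N\oplus E_k,
\end{equation}
where
\[
\Phi=\sum_{l\leq\sqrt K}(a^{\alpha_l}-1)\varphi_l-\zeta\sum_{l>\sqrt K}\varphi_l .
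\]
The picture has been dilated by $K$, so that the layer has unit size. The term $\Phi$ continues the low modes of $\varphi$ almost harmonically along the end. It is this term that sends the horizontal coordinates to infinity.

We call $\{s\geq-s_0\}$ the \emph{collar}. Extend $\rho$ and $\psi$ from the collar so that they are comparable to $K$ and $K^\beta$ on the rest of $\Sigma$. Note that $\psi\leq C\rho$. Put
\[
\kappa=\frac1{4d},\qquad\varepsilon_K=K^{\kappa-1},\qquad\bar g=dt^2+a^2K^2g_S .
\]

\begin{lemma}\label{error}
For small $s_0$ and large $K$, the map $X_K$ is an immersion with uniformly bounded geometry at scale $\rho$. Its metric $g$, second fundamental form $A$ and mean curvature vector $H$ satisfy the following estimates, together with their derivatives at scale $\rho$.
\begin{enumerate}
\item In the collar, $|g-\bar g|\leq C(|s|+K^{-1})$ for $t\leq1$, and $|g-\bar g|\leq CK^{-1}t^{-7/4}$ for $t\geq1$.
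\item In the collar, $\rho|A|\leq C(e^{ct}+|s|)$ for $t\leq0$.
\item Everywhere, $\rho^2|H|\leq C\varepsilon_K\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{harm}, we have $\Delta_{\bar g}(hY_k)=0$. Also
\[
\Delta_{\bar g}=a^{-2d}\partial_z^2+(aK)^{-2}\Delta_{g_S},\qquad\bar g=dz^2+K^2g_S+|d(hY_k)|^2 .
\]

Consider first $t\leq1$. Here $X_K-(KX_0,0)=O(e^{ct})$ and $K\Phi=O(K^{-1}e^{ct})$, with all derivatives. The map $KX_0$ induces the metric $dz^2+K^2(g_S+O(|s|))$, and its second fundamental form is $O(K^{-1})$. This gives (1) and (2) in this region.

Since $X_0$ is minimal, $H=O(e^{ct})$, and $H=0$ outside the support of $\chi$. On the other hand, $\Delta_{\bar g}X_K=O(K^{-1})$ in the collar, so $H=\Delta_gX_K=O((1+|t|)/K)$ there. Use the second bound for $|t|\leq C\log K$ and the first bound elsewhere. Each quantity $\rho^{2+j}|\nabla^jH|$ is then at most $K^{-1}$ times a power of $\log K$. This proves (3) in this region.

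For $t\geq1$ we have $X_K=(U,hY_k)$, where
\begin{equation}\label{U}
U=K\bigl(X_0(\omega,s)-\varphi\bigr)+K\sum_{l\leq\sqrt K}a^{\alpha_l}\varphi_l,\qquad|s|\leq CK^{-1}t^{1-d}.
\end{equation}
Let $e$ be a $g_S$-unit vector, so that $e/(Ka)$ is a $\bar g$-unit vector. From $a^{\alpha_l}-1\leq C\alpha_lt^{1/8}$ and the decay of $\varphi_l$, we get
\[
\partial_tU=z'\nu+O(K^{-1}t^{-7/8}),\qquad dU\Bigl(\frac e{Ka}\Bigr)=\frac{d\varphi(e)}a+O(K^{-1}t^{-7/8}).
\]
The leading terms are orthogonal, and their lengths $z'$ and $a^{-1}$ are $O(t^{-1})$. This proves (1).

The first term of \eqref{U} has $\bar g$-Laplacian $O(K^{-1}t^{-3})$. By the choice of $\alpha_l$,
\[
\Delta_{\bar g}(a^{\alpha_l}\varphi_l)=\alpha_la^{\alpha_l-2}\bigl(aa''+(\alpha_l+d-1)(a'^2-1)\bigr)\varphi_l=O(\alpha_lt^{\alpha_l-4})\,\varphi_l .
\]
Hence $\Delta_{\bar g}X_K=O(K^{-1}t^{-3})$. Together with (1), this gives $H=O(K^{-1}t^{-11/4})$, which implies (3). Differentiating at scale $t$ preserves all these bounds. The bounded geometry follows from the same formulas and the derivative bounds for $Y_k$.
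\end{proof}

\section{Proof of Theorem \ref{end}}\label{sec:end}

For $T\geq K$, let $\Sigma_T=\Sigma^\circ\setminus\{t>T\}$. This is a compact manifold with boundary. Let $\|V\|_2$ be the supremum of $\psi^{-1}$ times the local $C^{2,1/2}$ norm of $V$ at scale $\rho$. Let $\|V\|_0$ be the supremum of $\rho^2\psi^{-1}$ times its local $C^{0,1/2}$ norm at scale $\rho$.

\subsection{The uniform linear estimate}

\begin{proposition}\label{linear}
Let $\widetilde X_K$ be immersions such that $\sup\rho^{j-1}|\nabla^j(\widetilde X_K-X_K)|\to0$ for each $j\geq0$. The case $\widetilde X_K=X_K$ is allowed. There is a constant $C$ such that, for all large $K$, all $T\geq K$ and all $\theta\in\Theta$, every normal field along $\widetilde X_K|_{\Sigma_T}$ that vanishes on $\partial\Sigma_T$ satisfies
\[
\|V\|_2\leq C\|L_\theta V\|_0 .
\]
\end{proposition}

\begin{proof}
By the Schauder estimates it suffices to bound $\sup|V|/\psi$. Suppose that this is impossible. Then there are $K_j\to\infty$, $T_j\geq K_j$, $\theta_j\to\theta\in\Theta$ and fields $V^{(j)}$ with
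\[
\sup|V^{(j)}|/\psi=1,\qquad\|L_{\theta_j}V^{(j)}\|_0\to0 .
\]

By \eqref{barrier} and Lemma \ref{error}(1), we can fix $s_0$ so small that $\Delta\psi\leq-c\rho^{-2}\psi$ in the collar for large $K$. Take a positive function $u$ on the compact manifold $\Sigma$ with $\Delta_\Sigma u=-1$, and put $\psi_1=c_1K^\beta u$. Recall that $\psi=K^\beta|s|^\beta$ in the collar. For small $c_1$ we have $\psi_1<\psi$ near $s=-s_0$, and $\psi<\psi_1$ for $s\geq-s_1$, where $s_1>0$ is independent of $K$. Outside $\{s>-s_1\}$ we have $\Delta\psi_1\leq-c\rho^{-2}\psi_1$.

Let $\tilde\psi$ be $\min\{\psi,\psi_1\}$ in the collar and $\psi_1$ elsewhere. It is comparable to $\psi$. At a maximum point $o_j$ of $|V^{(j)}|/\tilde\psi$, Kato's inequality gives
\begin{equation}\label{conc}
\rho^2|\At V^{(j)}|\geq c\psi .
\end{equation}
After passing to a subsequence, one of four cases occurs.

\emph{Case 1: $o_j$ stays in a compact subset of $\Sigma^\circ$.}
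The immersions $\widetilde X_K/K$ converge locally to $(X_0,0)$. The $\R^N$-components of $K_j^{-\beta}V^{(j)}$ subconverge to a solution of $L_\theta V=0$ on $\Sigma^\circ$. It is nonzero by \eqref{conc}, and $|V|\leq C|s|^\beta$ near $\partial\Sigma$. Interior estimates give $|\nabla V|\leq C|s|^{\beta-1}$, so $|\Delta V|\leq C|s|^{\beta-1}$. The barrier $|s|-|s|^{1+\beta}$ then gives $|V|\leq C|s|$. So $V$ lies in $H^1_0$ and is a Dirichlet solution. This contradicts $\Theta$-nondegeneracy.

\emph{Case 2: $s(o_j)\to0$ and $t(o_j)\to-\infty$.}
Here $\rho|A|\to0$ at $o_j$ by Lemma \ref{error}(2), which contradicts \eqref{conc}.

\emph{Case 3: $t(o_j)$ is bounded.}
Use normal coordinates $y$ about $\omega(o_j)$. By \eqref{ansatz} and Lemma \ref{hilbert}, the immersions converge, after isometries, to the layer inside $\R^N\oplus\E\oplus\E$. The fields subconverge weakly to a solution with $|V|\leq\psi$ and $\At V\not\equiv0$. The component of $V$ orthogonal to $\R^{d+1}\oplus\E$ decouples from the equation and is annihilated by $\At$. Discarding it, we contradict Proposition \ref{liouville}.

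\emph{Case 4: $t_j=t(o_j)\to+\infty$.}
Dilate by $t_j^{-1}$, and divide $V^{(j)}$ by $\psi(t_j)$. Since $|dU|=O(t^{-7/8})$, the immersions converge, after isometries, to the part $t\leq t_0$ of the cone, where $t_0=\lim T_j/t_j\in[1,\infty]$. As in Case 3, we obtain a nonzero solution with $|V|\leq Ct^{-1/2}$. If $t_0<\infty$, it vanishes at $t_0$ by the boundary Schauder estimates. This contradicts Lemma \ref{cone}.
\end{proof}

\subsection{The exact solution}
Let $\Pi$ be the normal projection along $X_K$. For a normal field $V$, write
\[
\Pi H(X_K+V)=H(X_K)+L_1V+\mathcal R(V).
\]
The geometry is bounded at scale $\rho$, and $\psi\leq C\rho$. So for fields of small norm,
\[
\|\mathcal R(V)-\mathcal R(V')\|_0\leq C\bigl(\|V\|_2+\|V'\|_2\bigr)\|V-V'\|_2 .
\]
The constant does not depend on the codimension, since the mean curvature is built from the derivatives of the immersion using only inner products and the inverse metric.

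By Proposition \ref{linear} and the Fredholm alternative, $L_1$ is uniformly invertible on $\Sigma_T$ under the Dirichlet condition. By Lemma \ref{error}, $\|H(X_K)\|_0\leq C\varepsilon_K$. For large $K$, the contraction principle therefore solves $\Pi H(X_K+V)=0$ on each $\Sigma_T$, with $\|V\|_2\leq C\varepsilon_K$. Let $T\to\infty$ along a subsequence, with $K$ fixed. We obtain a solution $V$ on $\Sigma^\circ$, and interior estimates give
\begin{equation}\label{Vest}
\rho^j|\nabla^jV|\leq C_j\varepsilon_K\psi\qquad(j\geq0).
\end{equation}
The normal spaces of $X_K+V$ are close to those of $X_K$, so $\Pi$ is injective on them. Hence $\widetilde X_K=X_K+V$ is minimal.

\subsection{The graph property}
Let $x:\Sigma^\circ\to\R^n$ consist of the first $n$ components of $\widetilde X_K/K$, and let $x_0$ consist of those of $X_0$. We show that $x$ is a diffeomorphism.

Outside $\{t>1\}$, the function $z'$ is bounded below. By \eqref{ansatz} and \eqref{Vest}, $x-x_0\to0$ there in the $C^1$ norm of $\Sigma$. So $dx$ is invertible in this region.

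For $t\geq1$, recall that the first $n$ components of $\varphi$ are harmonics of degree one. By \eqref{U},
\begin{equation}\label{x}
x=Ra^{\alpha_1}\omega+\bigl(x_0(\omega,s)-R\omega\bigr)+K^{-1}V_x ,
\end{equation}
where $V_x$ denotes the first $n$ components of $V$. For a $g_S$-unit vector $e$, it follows that
\begin{align*}
dx(e)&=Ra^{\alpha_1}e+O(\varepsilon_K),\\
K\partial_tx&=z'\bigl(\nu_x+O(K^{-1})\bigr)+KR\alpha_1a^{\alpha_1-1}a'\,\omega+O(\varepsilon_Kt^{-3/2}).
\end{align*}
Put $\Lambda=t^{-d}+K^{-1}t^{\alpha_1-1}$. The first two terms of $K\partial_tx$ are $O(\Lambda)$. Since $\nu_x\cdot\omega>0$ and $\alpha_1\asymp K^{-2}$, the component of their sum along $\omega$ is at least $c\Lambda$. For the last term,
\[
\frac{\varepsilon_Kt^{-3/2}}{\Lambda}\leq
\begin{cases}
K^{\kappa-1+3d\kappa},&1\leq t\leq K^{3\kappa},\\
K^{-\kappa/2},&t\geq K^{3\kappa}.
\end{cases}
\]
Both bounds tend to zero, because $(3d+1)\kappa<1$. So $dx$ is invertible for $t\geq1$ as well.

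By \eqref{x}, $|x|\to\infty$ as $t\to\infty$. Thus $x$ is a proper local diffeomorphism, and hence a covering of $\R^n$. Since $\Sigma^\circ$ is connected, $x$ is a diffeomorphism. Therefore $\widetilde X_K/K$ parametrizes the graph of an entire solution $F_K:\R^n\to\R^m\oplus E_k$.

On compact subsets of $\Sigma^\circ$, the map $\widetilde X_K/K-(X_0,0)$ tends to zero with all derivatives, by \eqref{ansatz} and \eqref{Vest}. So $f$ is the limit of the $F_K$. For fixed $K$, as $t\to\infty$, we have $|\widetilde X_K|=t+o(t)$, and the induced metric is asymptotic to $dt^2+t^2K^2g_S$. Hence the graph has Euclidean volume growth.

\subsection{Stability}
Suppose that $\Theta=[0,1]$. By \eqref{Vest}, Proposition \ref{linear} applies to the minimal immersions $\widetilde X_K$. So for large $K$, no operator $L_\theta$ with $\theta\in[0,1]$ has a Dirichlet kernel on any $\Sigma_T$ with $T\geq K$. The lowest Dirichlet eigenvalue of $-L_\theta$ on $\Sigma_T$ is continuous in $\theta$, and it is positive for $\theta=0$. It is therefore positive for $\theta=1$. The domains $\Sigma_T$ exhaust the graph, so $F_K$ is stable. This completes the proof of Theorem \ref{end}.

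\section{Proof of Theorem \ref{main}}\label{sec:main}

Consider balls $B'$ that are concentric with $B$, are slightly larger, and have closure in the domain of $f$. By unique continuation, each Dirichlet eigenvalue of $-L_1$ on the graph over $B'$ is a strictly decreasing function of the radius; see \cite{Smale,Simons}. So zero is an eigenvalue for at most countably many radii, and we may choose $B'$ on which $f$ is $\{1\}$-nondegenerate.

If $f$ is stable, the same monotonicity shows that the lowest eigenvalue on $B'$ is positive. Since $\At\geq0$, we have $-L_\theta\geq-L_1$. In this case $f$ is therefore $[0,1]$-nondegenerate on $B'$.

Let $\gamma'$ be a constant multiple of the standard metric of $\partial B'$ that exceeds the boundary metric of $f$. By Theorem \ref{metric}, there is a solution on $\overline{B'}$ with boundary metric $\gamma'$ and the same nondegeneracy, which is within $\varepsilon/2$ of $(f,0)$ in $C^\ell(\overline B)$. Theorem \ref{end}, applied to this solution, gives the required $F$.

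\appendix

\section{The Two-Dimensional Case}\label{app}

\begin{proposition}
Let $n=2$, and let $f$ be a limit of entire solutions of arbitrary codimensions. Then the matrix $g/\sqrt{\det g}$ of $f$ is constant. In particular, Scherk's solution $\log(\cos x^2/\cos x^1)$ on a disk about the origin is not such a limit.
\end{proposition}

\begin{proof}
By a theorem of Osserman \cite[Theorem 5.1]{Os}, for every entire solution on $\R^2$, in any codimension, some linear change of the coordinates is isothermal. Thus $g/\sqrt{\det g}$ is constant for entire solutions, and this property passes to $C^1$ limits. For Scherk's solution, $g=I+Df\otimes Df$ is a multiple of the identity at the origin and at no other point of the disk.
\end{proof}

\end{document}
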